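\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem*{thm*}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\Mb}{\overline{M}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\pt}{\mathsf{p}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\vir}{\mathrm{vir}}
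\newcommand{\QM}{\mathrm{QMod}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\dbl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Genus two GW theory of $K3^{[2]}$]{Genus two Gromov--Witten theory of $K3^{[2]}$:\\ The Yau--Zaslow formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the reduced genus $2$ Gromov--Witten invariants of hyperk\"ahler fourfolds of $K3^{[2]}$ type in all primitive curve classes. This proves the four-dimensional Yau--Zaslow formula for Gopakumar--Vafa invariants, which Cao--Oberdieck--Toda \cite{COT} derived from two conjectures of Oberdieck. The main step is a crepant resolution correspondence, in all genera and primitive classes, for the Hilbert scheme of two points on a $K3$ surface.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

A smooth projective fourfold $X$ is of \emph{$K3^{[2]}$ type} if it is deformation equivalent to the Hilbert scheme $S^{[2]}$ of two points on a $K3$ surface $S$. The group $H^2(X)$ carries the Beauville--Bogomolov--Fujiki form $(-,-)$. To a curve class $\beta\in H_2(X,\mathbb{Z})$ we attach a class $h\in H^2(X,\mathbb{Q})$ and a number $N$ by
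\[
(h,D)=\beta\cdot D\quad\text{for all }D\in H^2(X),\qquad N=(h,h).
\]

The symplectic form of $X$ forces the ordinary Gromov--Witten invariants in nonzero classes to vanish. One works instead with the reduced virtual class, which has dimension $2-g+n$, and with the invariants
\[
\langle\gamma_1,\dots,\gamma_n\rangle_{g,\beta}=\int_{[\Mb_{g,n}(X,\beta)]^{\red}}\prod_{j=1}^n\ev_j^*(\gamma_j).
\]
These vanish for $g\geq3$. In genus $1$ and $2$ they are determined by one cohomology class and one number. When $\beta$ is primitive, these have the form
\begin{equation}\label{eq:ABI}
\ev_*[\Mb_{1,1}(X,\beta)]^{\red}=\tfrac12\cA[N]\,h^2+\cB[N]\,c_2(X),\qquad \langle\ \rangle_{2,\beta}=\cI[N],
\end{equation}
where $\cA[N]$, $\cB[N]$, $\cI[N]$ depend only on $N$. Cao--Oberdieck--Toda \cite{COT} correct $\cI[N]$ by terms of lower genus to define a Gopakumar--Vafa invariant $n_{2,\beta}=\widetilde{\cI}[N]$, see (\ref{eq:GV}) below. It is a virtual count of isolated genus $2$ curves, and it plays the role that the number of rational curves plays on a $K3$ surface.

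For any such collection of numbers $\Phi[N]$ we form the generating series
\begin{equation}\label{eq:series}
\Phi=\sum_{n,k\in\mathbb{Z}}\Phi\big[2n-\tfrac{k^2}{2}\big]\,q^ny^k.
\end{equation}
Let $E_2,E_4,E_6$ be the Eisenstein series with constant term $1$, let $\Delta=q\prod_{m\geq1}(1-q^m)^{24}$, and set
\begin{align*}
\phi&=\frac{y+2+y^{-1}}{\Delta}\prod_{m\geq1}\frac{(1+yq^m)^2(1+y^{-1}q^m)^2}{(1-q^m)^4},\\
\wp&=\frac1{12}-\frac{y}{(1+y)^2}+\sum_{n\geq1}\sum_{m\mid n}m\big((-y)^m-2+(-y)^{-m}\big)q^n.
\end{align*}

Oberdieck computed the genus $0$ invariants of $S^{[2]}$ in primitive classes \cite{O1}. In \cite{O3} he conjectured that the generating series of $S^{[n]}$ are quasi-Jacobi forms which satisfy a holomorphic anomaly equation, and he proved both conjectures in genus $0$ with at most three markings. Assuming the two conjectures in genus $1$ and $2$, Cao--Oberdieck--Toda found closed expressions for $\cA$, $\cB$, $\cI$ and $\widetilde{\cI}$. They proposed the last one as a Yau--Zaslow formula in dimension four. We prove these formulas unconditionally.

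\begin{thm*}[Crepant resolution and the Yau--Zaslow formula]\hfill
\begin{enumerate}
\item (=Theorem \ref{thm:crc}) In every genus, the reduced invariants of $S^{[2]}$ in the classes lying over a primitive class of $S$ agree, after the change of variables $y=-e^{\ii x}$, with integrals of the Gromov--Witten classes of $S$ over spaces of admissible double covers.

\item (=Theorem \ref{thm:main}) The genus $1$ and genus $2$ series of fourfolds of $K3^{[2]}$ type are
\begin{align*}
\cA&=\phi\left(\frac{E_2}{4}\,\wp+\frac{9E_2^2+E_4}{96}\right),\\
\cB&=\phi\left(\frac{5E_2^2-E_4}{384}\,\wp+\frac{15E_2^3+5E_2E_4}{4608}\right),\\
\cI&=\phi\left(\frac{5E_2^3+5E_2E_4-4E_6}{384}\,\wp+\frac{75E_2^4+42E_2^2E_4+16E_2E_6-13E_4^2}{18432}\right).
\end{align*}

\item (=Corollary \ref{cor:GV}) The genus $2$ Gopakumar--Vafa invariants in primitive classes are given by
\begin{multline*}
\widetilde{\cI}=\cI+\phi\Big(\big(\tfrac{35}{384}E_2^2-\tfrac{47}{384}E_4-\tfrac{71}{64}E_2+\tfrac98\big)\wp-\tfrac5{512}E_2^3+\tfrac5{4608}E_2E_4\\
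-\tfrac5{1152}E_6+\tfrac{27}{512}E_2^2-\tfrac{23}{1536}E_4-\tfrac5{32}E_2+\tfrac18\Big).
\end{multline*}
\end{enumerate}
\end{thm*}

The coefficients of $\widetilde{\cI}$ are tabulated in \cite{COT}. The first nonzero one is $\widetilde{\cI}[11/2]=3465$, which belongs to the minimal curve class of a Debarre--Voisin fourfold. Our results concern virtual counts. We do not address whether $n_{2,\beta}$ is an actual number of smooth curves, and of Oberdieck's conjectures we prove only the cases that the formulas require (Theorem \ref{thm:hae}).

As in \cite{O3}, the anomaly equations are imported from the $K3$ surface, where they are a theorem of Oberdieck--Pixton \cite{OP}. In \cite{O3} the passage between $S$ and $S^{[n]}$ goes through the Gromov--Witten/stable pairs correspondence for $S\times C$ with a fixed curve $C$. The invariants (\ref{eq:ABI}) require $C$ to vary in moduli, and part (1) of the Main Theorem provides a passage that allows this. To prove it, we deform to an irreducible curve class on $S$ and degenerate to the normal cone of the diagonal. The part of a curve that falls into the normal cone then lies over a point of $S$. This reduces the problem to the $A_1$ singularity, where it follows from the comparison of Givental--Teleman $R$-matrices by Pandharipande--Tseng \cite{PT} and an identity between $I$-functions.

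The equation of \cite{OP} is proved there only after pairing with tautological classes, while loci of double covers need not be tautological. This causes no difficulty, because a series of the form (\ref{eq:series}) is determined by two Taylor coefficients in $x$. These involve covers of genus at most $4$, where all the relevant cohomology is tautological.

Section \ref{sec:reduced} collects the consequences of deformation invariance and of the WDVV equation. Section \ref{sec:jacobi} describes the spaces of functions that occur. The crepant resolution correspondence is proved in Section \ref{sec:crc}. The anomaly equations are derived in Section \ref{sec:hae} and solved in Section \ref{sec:formulas}. Appendix \ref{app:local} treats the $A_1$ singularity, and Appendix \ref{app:initial} supplies the initial conditions.

The correspondence in part (1) has the shape predicted by Bryan--Graber \cite{BG}. For ordinary invariants of Hilbert schemes of points, it was proved by Wise \cite{Wi} for two points on $\mathbb{P}^2$ in genus $0$, in \cite{PT} for $\mathbb{C}^2$, and by Nesterov \cite{Ne} for classes contracted by the Hilbert--Chow morphism. Reducing a birational comparison to a local model by degeneration goes back to Li--Ruan \cite{LR}. The calculation in Appendix \ref{app:local} is a relative form of the matching of disk functions by Brini--Cavalieri--Ross \cite{BCR}. Elliptic curves with fixed $j$-invariant on $K3^{[2]}$ type fourfolds are studied in \cite{NO}.

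\section{Reduced Gromov--Witten theory}\label{sec:reduced}

\subsection{Cohomology}
Cohomology is taken with complex coefficients, and $\ii=\sqrt{-1}$. Let $X$ be of $K3^{[2]}$ type and write $c_2=c_2(X)$. We have $\dim H^2(X)=23$ and $H^4(X)=\Sym^2H^2(X)$. The class $c_2$ is $\frac65$ times the dual of the form $(-,-)$, and
\begin{equation}\label{eq:fujiki}
\begin{gathered}
\int_XD_1D_2D_3D_4=(D_1,D_2)(D_3,D_4)+(D_1,D_3)(D_2,D_4)+(D_1,D_4)(D_2,D_3),\\
\int_Xc_2D_1D_2=30(D_1,D_2),\qquad \int_Xc_2^2=828.
\end{gathered}
\end{equation}

Now let $X=S^{[2]}$. Let $\iota:E\to X$ be the exceptional divisor of $X\to\Sym^2S$. It is a $\mathbb{P}^1$-bundle $p:E\to S$, and we denote the class of a fiber by $A$. The class $\delta=\frac12[E]$ satisfies $(\delta,\delta)=-2$ and $\delta\cdot A=-1$. For $a,b\in H^*(S)$ put
\[
[a,b]=a\otimes b+b\otimes a\in H^*(\Sym^2S)\subset H^*(X).
\]
A divisor $a$ on $S$ is identified with the divisor $[1,a]$ on $X$. Then $H^2(X)$ is the orthogonal sum of $H^2(S)$ and $\mathbb{C}\delta$, and $H_2(X,\mathbb{Z})=H_2(S,\mathbb{Z})\oplus\mathbb{Z}A$. The class of a point of $S$ is denoted by $\pt$.

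For generating series we take $S$ to be a general elliptic $K3$ surface with section $B$ and fiber $F$. Let $V\subset H^2(S)$ be the orthogonal complement of $B$ and $F$, and let $\beta_n=B+(n+1)F$. The primitive class $\beta_n+kA$ has
\begin{equation}\label{eq:h}
h=\beta_n+\tfrac k2\delta,\qquad N=2n-\tfrac{k^2}2,\qquad (h,F)=1.
\end{equation}

\subsection{Deformation invariance}
We use the following known consequence of the global Torelli theorem and of the description of the monodromy group, see \cite{OSY}, \cite{O2} and \cite[Section 4]{O3}.

\begin{prop}\label{prop:def}
Let $X$ be of $K3^{[2]}$ type, and let $\beta\in H_2(X,\mathbb{Z})$ be a primitive Hodge class of positive degree on some ample class. Then (\ref{eq:ABI}) holds with coefficients depending only on $N$. There are also numbers $\cF[N]$ and $\cG[N]$ such that
\[
\ev_*[\Mb_{0,1}(X,\beta)]^{\red}=\cG[N]\,h,\qquad \langle D^2,D^2\rangle_{0,\beta}=\cF[N]
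\]
for every $D\in H^2(X)$ with $(D,D)=0$ and $(h,D)=1$. If $N<-5/2$, then all reduced invariants in class $\beta$ vanish.
\end{prop}

From now on $\langle\cdots\rangle_g$ denotes the series $\sum_{n,k}\langle\cdots\rangle_{g,\beta_n+kA}\,q^ny^k$. An insertion involving $h$ or $\beta_n$, and a factor $N$ or $k$, is understood coefficient by coefficient. For example, (\ref{eq:ABI}) and (\ref{eq:fujiki}) give
\begin{equation}\label{eq:genus1}
\langle F^2\rangle_1=\cA,\qquad \langle F\delta\rangle_1=-k\cA,\qquad \langle Fh\rangle_1=\tfrac32N\cA+30\cB.
\end{equation}

\subsection{The two-point function}
Set $\cJ=N\cF+4\cG$.

\begin{lem}\label{lem:2pt}
Let $\gamma\in H^4(X)$ and $D,D'\in H^2(X)$ with $(h,D)=0$. In class $\beta_n+kA$ we have
\begin{align}
\langle\gamma,DD'\rangle_0&=\cG\,(h,D')\int_X\gamma hD,\label{eq:2pt1}\\
\langle\gamma,F^2\rangle_0&=\int_X\gamma\left(\tfrac12\cF h^2+2\cG Fh-\tfrac1{60}\cJ c_2\right),\label{eq:2pt2}\\
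\langle\gamma,Fh\rangle_0&=N\langle\gamma,F^2\rangle_0+\cG\int_X\gamma h(h-NF).\label{eq:2pt3}
\end{align}
\end{lem}

\begin{proof}
In each term of the reduced WDVV equation, one of the two factors has degree $0$. Hence
\[
\langle D\gamma,D',F\rangle_0+\langle D,\gamma,D'F\rangle_0=\langle DD',\gamma,F\rangle_0+\langle D,D',\gamma F\rangle_0.
\]
By the divisor equation, the second term on each side vanishes, and what remains is (\ref{eq:2pt1}).

The space $H^4(X)$ is spanned by $F^2$ and the products $DD'$. For $\gamma=F^2$ both sides of (\ref{eq:2pt2}) equal $\cF$. For $\gamma=DD'$ both sides equal $2\cG(F,D)(h,D')$, by (\ref{eq:2pt1}) and (\ref{eq:fujiki}). Finally, (\ref{eq:2pt3}) is (\ref{eq:2pt1}) with $D=h-NF$ and $D'=F$.
\end{proof}

\section{Spaces of quasi-Jacobi forms}\label{sec:jacobi}

Let $\QM_w$ be the weight $w$ part of $\QM=\mathbb{C}[E_2,E_4,E_6]$, and let $C_2=-E_2/24$. Define
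\[
\mathsf{J}_w=\{\phi\,(a\wp+b)\ :\ a\in\QM_w,\ b\in\QM_{w+2}\}.
\]
We say that a series is of \emph{theta type} if it has the form (\ref{eq:series}) with $\Phi[N]=0$ for $N<-5/2$. The series $\cF,\cG,\cA,\cB,\cI$ are of theta type by Proposition \ref{prop:def}. So are the elements of $\mathsf{J}_w$, since $\Delta\phi$ and $\Delta\phi\wp$ are, in the variable $-y$, the generators of weights $-2$ and $0$ of the module of weak Jacobi forms of index $1$ \cite{EZ}.

Each power of $q$ in a series of theta type has a Laurent polynomial in $y$ as its coefficient. We may therefore substitute
\[
y=-e^{\ii x}
\]
and obtain an even power series in $x$. The classical Taylor expansions are
\begin{equation}\label{eq:taylor}
\phi=\frac{x^2}{\Delta}\exp\Big(2C_2x^2+\sum_{j\geq2}f_{2j}x^{2j}\Big),\qquad \wp=-\frac1{x^2}+\sum_{j\geq2}f'_{2j}x^{2j-2},
\end{equation}
with modular forms $f_{2j},f'_{2j}$ of weight $2j$. Thus the coefficient of $x^j$ in an element of $\mathsf{J}_w$ lies in $\Delta^{-1}\QM_{w+j}$.

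\begin{lem}\label{lem:theta}
Let $\Phi$ be of theta type.
\begin{enumerate}
\item If $\Phi\equiv0\bmod x^4$, then $\Phi=0$.
\item If the coefficients of $x^0$ and $x^2$ in $\Delta\Phi$ lie in $\QM_w$ and $\QM_{w+2}$ respectively, then $\Phi\in\mathsf{J}_w$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $\Phi\neq0$. A monomial $q^ny^k$ with $|k|\geq2$ has the same coefficient as a monomial with smaller $n$. So the lowest power of $q$ in $\Phi$ has a coefficient of the form $c+c'(y+y^{-1})=c-2c'\cos x$, which is nonzero modulo $x^4$. This proves (1). By (\ref{eq:taylor}),
\begin{equation}\label{eq:mod4}
\Delta\phi\,(a\wp+b)\equiv-a+(b-2C_2a)x^2\mod x^4.
\end{equation}
Under the assumption of (2), we can choose $a$ and $b$ so that this agrees with $\Delta\Phi$, and then apply (1).
\end{proof}

Multiplication of the coefficients by $k$ is the operator $-\ii\partial_x$, and multiplication by $N$ is the heat operator $\sH=2q\partial_q+\frac12\partial_x^2$. On $\Delta^{-1}\QM[\![x]\!]$ we also have the operator
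\[
\sd=\frac{d}{dC_2}-2x^2.
\]
From (\ref{eq:taylor}) and the Leibniz rule we get
\begin{equation}\label{eq:d}
\sd\big(\phi(a\wp+b)\big)=-24\,\phi\Big(\frac{\partial a}{\partial E_2}\wp+\frac{\partial b}{\partial E_2}\Big),\qquad
\sd\,\partial_x^2=\partial_x^2\,\sd+8x\partial_x+4.
\end{equation}

\begin{lem}\label{lem:heat}
Write $\dot a=q\partial_qa$. We have
\[
\sH\big(\phi(a\wp+b)\big)=\phi\Big(\big(2\dot a-\tfrac{25}{12}E_2a-b\big)\wp+2\dot b-\tfrac{29}{12}E_2b-\tfrac5{144}E_4a\Big).
\]
\end{lem}

\begin{proof}
The operator $\sH-\frac{2w-1}{12}E_2$ takes Jacobi forms of index $1$ and weight $w$ to Jacobi forms of weight $w+2$ \cite{EZ}. The weights of $\phi$ and $\phi\wp$ are $-14$ and $-12$. Hence there are constants $c,c'$ with
\[
\sH\phi=-\tfrac{29}{12}E_2\phi+c\,\phi\wp,\qquad \sH(\phi\wp)=-\tfrac{25}{12}E_2\phi\wp+c'E_4\phi.
\]
The coefficients of $q^{-1}y$ give $c=-1$ and $c'=-5/144$. The general formula follows from the Leibniz rule.
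\end{proof}

\section{Crepant resolution correspondence}\label{sec:crc}

\subsection{Double covers}
In this section $S$ is any projective $K3$ surface, $X=S^{[2]}$, and $\beta\in H_2(S,\mathbb{Z})$ is primitive and effective. For $a_1,\dots,a_n\in H^*(S)$, let
\[
\cK_\beta(a_1,\dots,a_n)\in H^*(\Mb_{g,n})
\]
be the push-forward of $\prod_j\ev_j^*(a_j)\cap[\Mb_{g,n}(S,\beta)]^{\red}$. Let $\mathbb{E}$ denote the Hodge bundle. By Mumford's relation, $e(\mathbb{E}^\vee\otimes T_S)=c_2(S)^g$. The ordinary Gromov--Witten class of degree $0$ is therefore
\begin{equation}\label{eq:omega}
\omega(a_1,\dots,a_n)=\int_Sc_2(S)^ga_1\cdots a_n\in H^0(\Mb_{g,n}).
\end{equation}
On a moduli space of disconnected stable curves, we define $\cK_\beta$ by putting $\cK_\beta$ on one connected component and $\omega$ on the others, and summing over the choice of the component. With this convention, the pull-back of $\cK_\beta$ under any gluing map is obtained by inserting the diagonal class $\sum_je_j\otimes e^j$ of $S$ at the two branches \cite{MPT}.

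Let $\Hb_{g,r,m}$ be the smooth proper stack of admissible double covers $\widetilde C\to C$, where $C$ is a stable curve of genus $g$ with $r+m$ ordered markings. The cover is branched at the last $m$ markings, which we call \emph{twisted}, and a preimage of each of the first $r$ markings is chosen. The curve $\widetilde C$ may be disconnected. It is stable with $2r+m$ markings, and we write $\rho$ for the resulting map to the moduli of such curves.

Let $\mathbb{V}=H^*(\Sym^2S)\oplus H^*(S)$, and write $\hat\alpha$ for the element of the second summand given by $\alpha\in H^*(S)$. For $\gamma_j\in H^*(\Sym^2S)$, define
\begin{equation}\label{eq:sym}
\langle\gamma_1,\dots,\gamma_r,\hat\alpha_1,\dots,\hat\alpha_m\rangle^{\Sym}_{g,\beta}=2^{-r}\int_{\Hb_{g,r,m}}\rho^*\cK_\beta(\gamma_1,\dots,\gamma_r,\alpha_1,\dots,\alpha_m),
\end{equation}
where the tensor $\gamma_j$ is inserted at the two preimages of the $j$-th marking. For $v_j\in\mathbb{V}$ and $2g-2+n>0$, put
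\[
\dbl{v_1,\dots,v_n}_{g,\beta}=\sum_{m\geq0}\frac{x^m}{m!}\langle v_1,\dots,v_n,\underbrace{\hat1,\dots,\hat1}_{m}\rangle^{\Sym}_{g,\beta}.
\]
Let $\mathsf{L}:\mathbb{V}\to H^*(X)$ be the isomorphism
\[
\mathsf{L}(\gamma)=\gamma,\qquad \mathsf{L}(\hat\alpha)=\frac1{2\ii}\,\iota_*p^*\alpha.
\]

\begin{thm}\label{thm:crc}
Let $\beta$ be primitive and effective, and let $2g-2+n>0$. Under $y=-e^{\ii x}$ we have
\[
\sum_{k\in\mathbb{Z}}\langle\mathsf{L}v_1,\dots,\mathsf{L}v_n\rangle_{g,\beta+kA}\,y^k=\dbl{v_1,\dots,v_n}_{g,\beta}.
\]
\end{thm}

The sum on the left is finite by Proposition \ref{prop:def}. The proof occupies the rest of this section.

\subsection{A family of $K3$ surfaces}
Both sides of Theorem \ref{thm:crc} are invariant under deformations of $(S,\beta)$, and the deformation type depends only on $\beta^2$. We may therefore assume that $\beta$ is \emph{irreducible}, that is, not a sum of two nonzero effective classes. For $\beta^2=-2$ or $0$, take the section or the fiber of a general elliptic $K3$ surface. For $\beta^2>0$, take a surface whose Picard lattice is the orthogonal sum $\mathbb{Z}\beta\oplus\langle-4\rangle$. No $(-2)$-class is orthogonal to $\beta$, so $\beta$ can be taken to be ample. Every curve then has $\beta$-degree at least $\beta^2$.

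In each case $S$ has an ample class that is not proportional to $\beta$. Hence there is a smooth projective family $\cS\to Q$ over a smooth pointed curve $(Q,0)$, with central fiber $S$, along which $\beta$ does not remain Hodge to first order.

For a family over $Q$, the \emph{fiberwise virtual class} is the virtual class of the stack of maps to the fibers. It is defined by the relative tangent bundle, over the product of $Q$ with the stack of source curves. In each of the families below, the maps to the central fiber that lie over the class $\beta$ form an open and closed substack, and we restrict to it. For $\cS\to Q$ and $\cS^{[2]}\to Q$, the fiberwise virtual classes are the reduced classes of $S$ and $X$, see \cite{MP,KT,O2}. The third family we need is
\[
\cX=[(\cS\times_Q\cS)/\mathfrak{S}_2]\longrightarrow Q.
\]
We follow the conventions of \cite{AGV} for orbifold invariants.

\begin{lem}\label{lem:product}
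The numbers (\ref{eq:sym}) are the fiberwise Gromov--Witten invariants of $\cX$ in class $\beta$, where $\hat\alpha$ is the class $\alpha$ on the twisted sector.
\end{lem}

\begin{proof}
We use the argument of Behrend \cite{Be} and Costello \cite{Co}. A twisted stable map to a fiber of $\cX$ consists of an admissible double cover $\widetilde C\to C$ of a prestable curve and a map $f$ from $\widetilde C$ to a fiber of $\cS$, such that $f$ is nonconstant on some component over each unstable component of $C$. Let $M'$ be the stack of these maps, with a chosen preimage of each untwisted marking. It has degree $2^r$ over the stack of twisted stable maps.

Let $\Mb$, $\mathfrak{M}$ and $M$ be the stacks of possibly disconnected stable curves, prestable curves, and stable maps of class $\beta$ to the fibers of $\cS$, with the genus and markings of $\widetilde C$. Since $\beta$ is irreducible, exactly one connected component of a map in $M$ is not contracted. The fiberwise virtual class of $M$ therefore induces $\cK_\beta$ on $\Mb$.

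Let $\mathfrak{D}$ be the stack of covers $\widetilde C\to C$ of prestable curves together with a partial stabilization $c:\widetilde C\to C'$ which is nonconstant on some component over each unstable component of $C$. Stabilizing $f$ gives $M'=\mathfrak{D}\times_{\mathfrak{M}}M$. Partial stabilizations extend uniquely to deformations, so $\mathfrak{D}$ is \'etale over the stack of covers of prestable curves. The obstruction theory of $M'$ over $\mathfrak{D}$ is given by $R\Gamma(\widetilde C,f^*T_{\cS/Q})$. It is pulled back from that of $M$ over $\mathfrak{M}$, because $Rc_*\mathcal{O}_{\widetilde C}=\mathcal{O}_{C'}$.

A component of $C$ is unstable exactly when the components over it are. We thus have a morphism
\[
\mathfrak{D}\longrightarrow\Hb_{g,r,m}\times_{\Mb}\mathfrak{M}.
\]
It is an isomorphism over the locus of smooth curves, which is dense on both sides. It is also proper. Indeed, a point of $\mathfrak{D}$ over $C'$ is the same as a twisted stable map to $[(C'\times C')/\mathfrak{S}_2]$ for which $\widetilde C\to C'$ has degree one and preserves the genus and the markings, and these conditions are closed. By the push-forward theorem \cite{Co,HW} and the flatness of $\mathfrak{M}\to\Mb$, the class $[M']^{\vir}$ pushes forward to $\rho^![M]^{\vir}$. Integration gives (\ref{eq:sym}).
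\end{proof}

\subsection{Degeneration to the normal cone}
Blow up $\Sym^2S\times\mathbb{A}^1$ along the reduced diagonal in the fiber over $0\in\mathbb{A}^1$. The special fiber becomes $X\cup_E\overline P$, where $\overline P\to S$ is the projective completion of the cone $T_S/\pm1$, and $E\subset\overline P$ is the divisor at infinity. The singular locus of the total space is a copy of $S\times\mathbb{A}^1$. It is disjoint from the component $X$, and along it the family is a locally trivial family of transverse $A_1$ singularities.

Passing to the minimal resolution, or to the canonical orbifold, gives two degenerations
\begin{equation}\label{eq:degs}
X\ \rightsquigarrow\ X\cup_EP,\qquad [(S\times S)/\mathfrak{S}_2]\ \rightsquigarrow\ X\cup_E\mathcal{P}.
\end{equation}
Here $P$ and $\mathcal{P}$ are the bundles associated to $T_S$ with fibers the Hirzebruch surface $\mathbb{F}_2$ and the stack $\mathbb{P}(1,1,2)$. Let $E_0\subset P$ be the exceptional divisor of $P\to\overline P$.

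Let $\mu=(\mu_1,\dots,\mu_\ell)$ be contact orders along $E$, with $\ell\geq1$. Evaluation at the relative markings defines series with coefficients in the cohomology of the $\ell$-fold fiber product $E\times_S\dots\times_SE$:
\begin{align*}
\mathsf{Z}_{g,\mu}&=\sum_{b}y^{-E_0\cdot b/2}\,\ev_*[\Mb_g(P,E;b,\mu)]^{\vir},\\
\mathsf{Z}^{\mathrm{orb}}_{g,\mu}&=\sum_{m\geq0}\frac{x^m}{m!}\,\ev_*[\Mb_{g,m}(\mathcal{P},E;\mu)]^{\vir}.
\end{align*}
In both series the maps are connected and lie in fibers over $S$. The first sum runs over the fiber classes $b$ with $E\cdot b=|\mu|$. In the second, all $m$ interior markings are twisted.

\begin{lem}\label{lem:Z}
After analytic continuation and the substitution $y^{1/2}=-\ii e^{\ii x/2}$, we have $\mathsf{Z}_{g,\mu}=\mathsf{Z}^{\mathrm{orb}}_{g,\mu}$.
\end{lem}

\begin{proof}
Each moduli space is the bundle associated to $T_S$ whose fiber is the corresponding moduli space for $\mathbb{F}_2$ or $\mathbb{P}(1,1,2)$. Its virtual class is the virtual class along the fibers multiplied by $e(\mathbb{E}^\vee\otimes T_S)$. So the two series are pulled back from $GL_2$-equivariant classes under the classifying map of $T_S$. An equality of such classes can be checked on the maximal torus, where it is Proposition \ref{prop:local}.
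\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crc}]
The construction of (\ref{eq:degs}) works in the family over $Q$, and we apply the degeneration formula \cite{Li,AF} to the fiberwise virtual classes. The proof in \cite{AF} pulls back identities of cycles from stacks of curves and expanded targets, and compares obstruction theories under gluing by the normalization sequence. It applies without change when these stacks are multiplied by $Q$ and tangent bundles are taken relative to $Q$. For the same formula with reduced classes, see also \cite{MPT}. Below, the factor on the side of $X$ is supported over $0\in Q$. The other factors may thus be restricted to the central fiber, where they become ordinary virtual classes.

We first determine which splittings occur. A curve in the diagonal of $\Sym^2S$ lies over twice an effective class of $S$. Since $\beta$ is irreducible, every connected component on the side of $P$ or $\mathcal{P}$ lies in a fiber over $S$. On the side of $X$, exactly one connected component lies over $\beta$. Any other would have class $jA$ with $j\geq0$, so its total contact order with $E$ would be $-2j\leq0$. This is impossible because the whole curve is connected.

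A splitting $\Gamma$ therefore consists of one connected relative map to $(X,E)$, with contact orders $\mu=(\mu_1,\dots,\mu_\ell)$ and class $\beta-\frac12|\mu|A$, and of connected maps in fiber classes. We index the latter by $v$. They have genera $g_v$ and nonempty contact vectors $\mu_v$ which partition $\mu$. Only finitely many $\mu$ occur, since $\beta-\frac12|\mu|A$ must be effective.

Next we distribute the insertions, which we take to be $\gamma_1,\dots,\gamma_r,\hat\alpha_1,\dots,\hat\alpha_s$. On $P$ and $\mathcal{P}$ the class $\gamma_j$ is pulled back from $S$. By the unit axiom, it contributes only when its marking is on the side of $X$.

In the orbifold degeneration, all twisted markings are on the side of $\mathcal{P}$. An insertion $\hat\alpha$ on the component $v$ acts on $\mathsf{Z}^{\mathrm{orb}}_{g_v,\mu_v}$ as $\alpha\,\partial_x$.

In the degeneration of $X$, the divisor $E$ specializes to $E_0$, which does not meet the component $X$. If the component $v$ has class $b_v$, the total class $\beta+kA$ therefore satisfies $y^k=\prod_vy^{-E_0\cdot b_v/2}$. Moreover, $\mathsf{L}(\hat\alpha)$ specializes to $\frac1{2\ii}\alpha[E_0]$ on $P$ and to $0$ on $X$. By the divisor equation, it acts on $\mathsf{Z}_{g_v,\mu_v}$ as $\ii\alpha\,y\partial_y=\alpha\,\partial_x$.

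Let $I_v\subset\{1,\dots,s\}$ be the set of these insertions on $v$, which we include in the data of $\Gamma$. The left side of the theorem is the finite sum
\[
\sum_\Gamma\frac{\mu_1\cdots\mu_\ell}{\ell!}\int_{[\Mb_\Gamma(X,E)]}\ \prod_{j=1}^r\ev_j^*(\gamma_j)\ \prod_v\ev_v^*\Big(\prod_{j\in I_v}\alpha_j\cdot\partial_x^{|I_v|}\mathsf{Z}_{g_v,\mu_v}\Big).
\]
Here $[\Mb_\Gamma(X,E)]$ is the fiberwise virtual class, $\ev_v$ is evaluation at the relative markings belonging to $v$, and the class in parentheses is pushed forward to the corresponding power of $E$. By Lemma \ref{lem:product}, the right side is the same sum with $\mathsf{Z}^{\mathrm{orb}}$ in place of $\mathsf{Z}$. The two sums agree by Lemma \ref{lem:Z}.
\end{proof}

\section{Holomorphic anomaly equations}\label{sec:hae}

We return to the elliptic $K3$ surface, and write $\cK=\sum_n\cK_{\beta_n}q^n$ and $\dbl{\cdots}_g=\sum_n\dbl{\cdots}_{g,\beta_n}q^n$.

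\subsection{The equation for the surface}
Let $\mathrm{gl}$ be the gluing map to $\Mb_{g,n}$ from the stack of stable curves with a chosen node and an ordering of its two branches. This stack is the union of $\Mb_{g-1,n+2}$ and of the products belonging to the ordered separating splittings.

\begin{prop}[\cite{MPT,BOPY,OP}]\label{prop:K3}
Assume $2<2g+n\leq10$. Let $a_1,\dots,a_n\in\{1,F\}\cup V$, and suppose that $s$ of these classes lie in $V$. Then $\cK(a_1,\dots,a_n)$ lies in $H^*(\Mb_{g,n})\otimes\Delta^{-1}\QM_{2g+s}$. Modulo $H^0(\Mb_{g,n})$, it satisfies
\begin{multline}\label{eq:K3hae}
\frac{d}{dC_2}\cK(a_1,\dots,a_n)=\mathrm{gl}_*\cK(a_1,\dots,a_n,1\otimes F+F\otimes1)\\
-2\sum_{j<l}\Big(\int_Sa_ja_l\Big)\cK(a_1,\dots,F,\dots,F,\dots,a_n),
\end{multline}
where $F$ replaces $a_j$ and $a_l$ in the last term.
\end{prop}

\begin{proof}
In this range all cohomology of $\Mb_{g,n}$ is tautological, see \cite{CL}. It is therefore enough to pair both statements with tautological classes. Quasimodularity is then \cite[Proposition 29]{MPT}, and the weight is given in \cite[Theorem 9]{BOPY}.

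The derivative is computed in \cite[Theorem 4]{OP} as a sum of five terms on $\Mb_{g,n}(\mathbb{P}^1,1)$. The third and fourth terms vanish for our insertions, which push forward to zero on $\mathbb{P}^1$ and are orthogonal to $F$. The fifth is the last term of (\ref{eq:K3hae}). The first two are boundary terms, in which the diagonal $1\otimes F+F\otimes1$ of $\mathbb{P}^1$ is inserted at a node. They push forward to the first term of (\ref{eq:K3hae}), together with the splittings whose nonconstant part has genus $0$ and at most one marking. By (\ref{eq:omega}), the latter push forward to classes in $H^0(\Mb_{g,n})$.
\end{proof}

\subsection{The equation for double covers}
Define
\[
\mathsf{U}=\sum_j\big([1,e_j]\otimes[F,e^j]+[F,e^j]\otimes[1,e_j]\big)+\hat1\otimes\hat F+\hat F\otimes\hat1\ \in\ \mathbb{V}\otimes\mathbb{V}.
\]

\begin{prop}\label{prop:symhae}
Let $\alpha=F$ or $\alpha\in V$. Put $\gamma=[\alpha,\alpha]$ and $a=\int_S\alpha^2$. The coefficients of $x^0$ and $x^2$ in $\Delta\dbl{\ }_2$ are quasimodular of weights $6$ and $8$. Those in $\Delta\dbl{\gamma}_1$ have weights $2$ and $4$ if $\alpha=F$, and weights $4$ and $6$ if $\alpha\in V$. Modulo $x^4$ we have
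\begin{align}
\sd\dbl{\ }_2&\equiv\dbl{\mathsf{U}}_1,\label{eq:sym2}\\
\sd\dbl{\gamma}_1&\equiv\dbl{\gamma,\mathsf{U}}_0+2ax\dbl{\hat F}_1-2a\dbl{[F,F]}_1.\label{eq:sym1}
\end{align}
\end{prop}

\begin{proof}
The coefficients in question are integrals over $\Hb_{2,0,m}$ and $\Hb_{1,1,m}$ with $m=0,2$. The connected covers lie in $\Mb_3$, $\Mb_{4,2}$, $\Mb_{1,2}$ and $\Mb_{2,4}$, where Proposition \ref{prop:K3} applies. On the loci of disconnected covers, $\cK$ and all terms of (\ref{eq:K3hae}) vanish. Indeed, every summand has a factor $\omega$ of genus $2$, or of genus $1$ with the insertion $\alpha$, or with the insertion $F$ and further insertions from $\{1,F\}\cup V$. This proves the statement on weights. It also shows that we may integrate (\ref{eq:K3hae}) over $\Hb_{g,r,m}$. Classes in $H^0$ do not contribute, because these spaces have positive dimension.

The last term of (\ref{eq:K3hae}) gives the last term of (\ref{eq:sym1}). For the first term, note that the smoothing parameter of any node of $\widetilde C$ is a local coordinate on $\Hb_{g,r,m}$. So $\rho$ is transverse to $\mathrm{gl}$, and their fiber product is the stack of covers with a chosen node of $\widetilde C$ and an ordering of its branches. We normalize the node of $C$ below it. There are two cases.
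\begin{itemize}
\item[(i)] The node is fixed by the involution. We obtain a cover with two more twisted markings, which carry $\hat1\otimes\hat F+\hat F\otimes\hat1$.
\item[(ii)] The node is not fixed. We obtain a cover with two more untwisted markings, each with a chosen preimage. The chosen preimages carry $1\otimes F+F\otimes1$. By the splitting property of $\cK$, their conjugates carry $\sum_je_j\otimes e^j$. The integral does not change if we average over the choices of the two preimages, and this gives $\frac14$ of the untwisted part of $\mathsf{U}$. The factor $\frac14$ is the one required by (\ref{eq:sym}) for two more untwisted markings.
\end{itemize}
In total, the new markings carry $\mathsf{U}$. The terms in which $C$ stays connected give $\dbl{\mathsf{U}}_1$ and $\dbl{\gamma,\mathsf{U}}_0$.

Suppose that $C$ becomes disconnected. One side then carries only factors $\omega$, which lie in $H^0$. This side must be a rational curve with three special points. It can lie on either branch, which gives a factor $2$. Since $\Hb_{0,1,2}$ is a point, a rational side with insertions $[a_1,a_2],\hat a_3,\hat a_4$ contributes $\int_Sa_1a_2a_3a_4$.

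If the two markings of the rational side carry $\hat1$ and $\hat1$, contraction with $\mathsf{U}$ leaves
\[
\sum_j\Big([1,e_j]\int_SFe^j+[F,e^j]\int_Se_j\Big)=2[1,F]
\]
on the other side. By Theorem \ref{thm:crc} and the divisor equation, the insertion $[1,F]$ can be removed. These terms therefore give $2\cdot\frac{x^2}2\cdot2=2x^2$ times the original series, which is the correction in the definition of $\sd$. If the two markings carry $\gamma$ and $\hat1$, contraction leaves $a\hat F$. These terms give $2ax\dbl{\hat F}_1$.
\end{proof}

\subsection{The equations for the Hilbert scheme}
Since $F|_E=2p^*F$, we have $\mathsf{L}(\hat F)=\frac1{2\ii}F\delta$. We also have $\mathsf{L}(\hat1)=-\ii\delta$ and $[F,F]=F^2$.

\begin{lem}\label{lem:U}
For $\gamma\in H^4(\Sym^2S)$ we have
\[
\dbl{\gamma,\mathsf{U}}_0=2\langle\gamma,Fh\rangle_0,\qquad\dbl{\mathsf{U}}_1=2\langle Fh\rangle_1,\qquad\dbl{\hat F}_1=\tfrac12\partial_x\cA.
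\]
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:crc}, and then the unit and divisor equations in class $\beta_n+kA$. In $\sum_j[1,e_j]\otimes[F,e^j]$, the term with $e_j=1$ gives zero, the terms with $e_j\in H^2(S)$ leave the insertion $[F,\beta_n]$, and the term with $e_j=\pt$ leaves $[1,\pt]$. The sum of these two insertions is the product $F\beta_n$ of divisors on $X$. The tensor $\hat1\otimes\hat F$ leaves $\ii k\cdot\frac1{2\ii}F\delta$. By (\ref{eq:h}), the total is $Fh$, and the other half of $\mathsf{U}$ gives the same. The last identity follows from (\ref{eq:genus1}).
\end{proof}

The next formulas are due to Oberdieck \cite{O1}. We include a short derivation, which fixes the signs in our conventions.

\begin{lem}\label{lem:FG}
We have $\cF=\phi$ and $\cG=\phi\,(-\wp+\frac1{12}E_2)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:theta} and (\ref{eq:mod4}), we must show that $\cF\equiv x^2/\Delta$ and $\cG\equiv1/\Delta$ modulo $x^4$. In genus $0$, the class $\cK$ vanishes if one insertion is $\pt$. By the Yau--Zaslow formula for $S$, the class $\cK(F,\dots,F)$ is $1/\Delta$ times the class of a point.

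We have $\cG=\dbl{[F,\pt],[1,F],[1,F]}_0$. Connected covers do not contribute, and the trivial cover contributes $\cK(F,F,F)\,\omega(\pt,1,1)=1/\Delta$.

The constant term of $\cF=\dbl{[F,F],[F,F],[1,F]}_0$ is zero, because $\omega(F,F,-)=0$. The coefficient of $x$ in $\partial_x\cF=\dbl{[F,F],[F,F],\hat1}_0$ is $1/\Delta$ times the degree of the map $\Hb_{0,2,2}\to\Mb_{0,4}$ which remembers the two conjugate pairs. Two general pairs of points on $\mathbb{P}^1$ determine the involution, and its fixed points have two orderings. So this degree is $2$.
\end{proof}

\begin{thm}\label{thm:hae}
We have $\cA\in\mathsf{J}_2$, $\cB\in\mathsf{J}_4$, $\cI\in\mathsf{J}_6$, and
\[
\sd\cA=2\sH\cF+4\cG,\qquad \sd\cB=-\tfrac1{30}\sH\cJ-\tfrac56\cA,\qquad \sd\cI=3\sH\cA+60\cB.
\]
\end{thm}

\begin{proof}
By Theorem \ref{thm:crc}, $\cA=\dbl{[F,F]}_1$ and $\cI=\dbl{\ }_2$. Proposition \ref{prop:symhae} and Lemma \ref{lem:theta}(2) give $\cA\in\mathsf{J}_2$ and $\cI\in\mathsf{J}_6$. By (\ref{eq:2pt3}), we have $\langle F^2,Fh\rangle_0=N\cF+2\cG$. Using Lemma \ref{lem:U} and (\ref{eq:genus1}), we see that (\ref{eq:sym1}) with $\alpha=F$ and (\ref{eq:sym2}) are the first and third equations modulo $x^4$. All terms are of theta type, so both equations hold exactly by Lemma \ref{lem:theta}(1).

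Now choose $\alpha\in V$ with $a=1$, and let $\gamma=[\alpha,\alpha]$. For $D,D'\in H^2(S)$ we have
\[
\int_X\gamma DD'=2(\alpha,D)(\alpha,D'),\qquad\int_X\gamma D\delta=0,\qquad\int_X\gamma\delta^2=-1.
\]
It follows that
\[
\int_X\gamma h^2=-\frac{k^2}4,\qquad\int_X\gamma Fh=0,\qquad\int_X\gamma c_2=\frac65\Big(2+\frac12\Big)=3.
\]
Hence $\dbl{\gamma}_1=3\cB+\frac18\partial_x^2\cA$. The coefficient of $x^j$ in $\Delta\,\partial_x^2\cA$ has weight $4+j$, so Proposition \ref{prop:symhae} and Lemma \ref{lem:theta}(2) give $\cB\in\mathsf{J}_4$. By Lemma \ref{lem:2pt},
\[
2\langle\gamma,Fh\rangle_0=-\frac{k^2}8(2N\cF+4\cG)-\frac1{10}N\cJ=\frac18\partial_x^2\,\sd\cA-\frac1{10}\sH\cJ.
\]
Equation (\ref{eq:sym1}) therefore reads
\[
3\,\sd\cB+\tfrac18\sd\,\partial_x^2\cA\equiv\tfrac18\partial_x^2\,\sd\cA-\tfrac1{10}\sH\cJ+x\partial_x\cA-2\cA\mod x^4.
\]
By the commutation relation in (\ref{eq:d}), this is $3\,\sd\cB\equiv-\frac1{10}\sH\cJ-\frac52\cA$. Lemma \ref{lem:theta}(1) turns the congruence into an equality.
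\end{proof}

\section{Formulas for the invariants}\label{sec:formulas}

\subsection{Gromov--Witten invariants}
Theorem \ref{thm:hae} leaves five constants undetermined. As in \cite{COT}, we fix them by evaluating a few invariants directly.

\begin{thm}\label{thm:main}
The series $\cA$, $\cB$ and $\cI$ are given by the formulas in part (2) of the Main Theorem.
\end{thm}

\begin{proof}
Put $\sigma=y+2+y^{-1}$. The definitions give
\[
\phi=\sigma q^{-1}+(2\sigma^2+24\sigma)+O(q),\qquad\phi\wp=\big(\tfrac1{12}\sigma-1\big)q^{-1}-\big(\tfrac56\sigma^2+24\big)+O(q).
\]
So a series $\Phi=\phi(a\wp+b)$ with $a=a_0+a_1q+\cdots$ and $b=b_0+b_1q+\cdots$ has
\[
\mathrm{in}(\Phi):=\big(\Phi[-\tfrac52],\Phi[-\tfrac12]\big)=\big(\tfrac1{12}a_0+b_0,\ \tfrac1{12}a_1-\tfrac{10}3a_0+b_1+32b_0\big).
\]
The kernels of $\sd$ on $\mathsf{J}_2$, $\mathsf{J}_4$, $\mathsf{J}_6$ have the bases $\{\phi E_4\}$, $\{\phi\wp E_4,\phi E_6\}$, $\{\phi\wp E_6,\phi E_4^2\}$. Their images under $\mathrm{in}$ are
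\[
\{(1,272)\},\qquad\{(\tfrac1{12},\tfrac{50}3),(1,-472)\},\qquad\{(\tfrac1{12},-\tfrac{136}3),(1,512)\}.
\]
Each of these sets is linearly independent. Hence an element $\Phi$ of one of the three spaces is determined by $\sd\Phi$ and $\mathrm{in}(\Phi)$. For the three claimed expressions we find
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|cccc|c}
&a_0&a_1&b_0&b_1&\mathrm{in}\\\hline
\cA&\frac14&-6&\frac5{48}&-2&(\frac18,0)\\
\cB&\frac1{96}&-\frac54&\frac5{1152}&0&(\frac1{192},0)\\
\cI&\frac1{64}&\frac{57}8&\frac5{768}&-\frac34&(\frac1{128},0)
\end{array}
\]
The last column agrees with the invariants computed in Lemmas \ref{lem:plane} and \ref{lem:fiber}.

It remains to compare derivatives. We use Lemma \ref{lem:heat} and Ramanujan's identities $\dot E_2=\frac1{12}(E_2^2-E_4)$ and $\dot E_4=\frac13(E_2E_4-E_6)$. Theorem \ref{thm:hae} and Lemma \ref{lem:FG} give
\[
\sd\cA=-\phi\big(6\wp+\tfrac92E_2\big).
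\]
By (\ref{eq:d}), the claimed expression for $\cA$ has this derivative, so the formula for $\cA$ holds. Next we calculate
\begin{equation}\label{eq:J}
\cJ=-5\phi\big(\wp+\tfrac5{12}E_2\big),\qquad\sH\cJ=50\cA.
\end{equation}
Thus $\sd\cB=-\frac52\cA$. The claimed expression for $\cB$ satisfies this equation, so the formula for $\cB$ holds. Finally,
\begin{equation}\label{eq:HA}
\sH\cA=-\phi\big(\tfrac5{96}(11E_2^2+E_4)\wp+\tfrac{25}{128}E_2^3+\tfrac{67}{1152}E_2E_4+\tfrac1{144}E_6\big),
\end{equation}
and therefore
\[
\sd\cI=3\sH\cA+60\cB=-\phi\big(\tfrac5{16}(3E_2^2+E_4)\wp+\tfrac{25}{64}E_2^3+\tfrac7{64}E_2E_4+\tfrac1{48}E_6\big).
\]
This is the derivative of the claimed expression for $\cI$.
\end{proof}

\subsection{Gopakumar--Vafa invariants}
Write $\tau_j(\gamma)$ for the insertion $\psi^j\ev^*(\gamma)$, and $\Delta_X$ for the class of the diagonal of $X$. For a primitive class, the definition of $n_{2,\beta}$ in \cite{COT} amounts to
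\begin{equation}\label{eq:GV}
n_{2,\beta}=\langle\ \rangle_{2,\beta}+\frac1{24}\langle c_2\rangle_{1,\beta}+\frac1{2\cdot24^2}\langle c_2,c_2\rangle_{0,\beta}-\frac1{24}N_{\mathrm{nodal},\beta},
\end{equation}
where $N_{\mathrm{nodal},\beta}=\frac12\big(\langle\Delta_X\rangle_{0,\beta}-\langle\tau_1(c_2)\rangle_{0,\beta}-\langle\tau_3(1)\rangle_{0,\beta}\big)$ is the virtual number of nodal rational curves. The following consequence of the formulas in Theorem \ref{thm:main} was worked out in \cite{COT}. We give the calculation for completeness.

\begin{cor}\label{cor:GV}
The series $\widetilde{\cI}$ is given by the formula in part (3) of the Main Theorem.
\end{cor}

\begin{proof}
By (\ref{eq:ABI}), $\langle c_2\rangle_1=15N\cA+828\cB$. Lemma \ref{lem:2pt} gives $\langle c_2,DD'\rangle_0=\frac65\cJ\,(h,D)(h,D')$ for all divisors $D,D'$. Together with (\ref{eq:J}), this yields $\langle c_2,c_2\rangle_0=\frac{36}{25}N\cJ=72\cA$.

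The invariant $\langle\Delta_X\rangle_0$ is the trace of the two-point function, viewed as an operator on $H^*(X)$. The trace on each of $H^2$ and $H^6$ is $N\cG$. Decompose $H^4=\Sym^2(h^\perp)\oplus Fh^\perp\oplus\mathbb{C}F^2$. By Lemma \ref{lem:2pt}, the three diagonal blocks have traces $0$, $22N\cG$ and $(\frac12-\frac1{50})N\cJ$. Hence $\langle\Delta_X\rangle_0=24N\cG+24\cA$.

The reduced topological recursion relation is $\langle\tau_j(\gamma),\gamma',\gamma''\rangle_0=\langle\tau_{j-1}(\gamma),\gamma'\gamma''\rangle_0$. We apply it with $(\gamma',\gamma'')=(F,F)$ and $(F^2,F)$. Since $F^3=0$, the divisor equation gives, for $j\geq1$,
\[
\langle\tau_j(\gamma)\rangle_0+2\langle\tau_{j-1}(\gamma F)\rangle_0+\langle\tau_{j-2}(\gamma F^2)\rangle_0=(-1)^{j-1}\langle\gamma F^{j-1},F^2\rangle_0,
\]
where $\tau_{-1}=0$. It follows that $\langle\tau_1(c_2)\rangle_0=\frac65\cJ-60\cG$. It also follows, successively, that $\langle\tau_1(F^2)\rangle_0=\cF$, $\langle\tau_2(F)\rangle_0=-3\cF$ and $\langle\tau_3(1)\rangle_0=6\cF$. Substitution into (\ref{eq:GV}) gives
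\[
\widetilde{\cI}=\cI+\tfrac58\sH\cA+\tfrac{69}2\cB-\tfrac7{16}\cA-\tfrac12\sH\cG+\tfrac1{40}\cJ-\tfrac54\cG+\tfrac18\cF.
\]
By Lemma \ref{lem:heat}, $\sH\cG=\phi(2E_2\wp-\frac3{16}E_2^2+\frac1{48}E_4)$. The formula now follows from (\ref{eq:J}), (\ref{eq:HA}), Lemma \ref{lem:FG} and Theorem \ref{thm:main}.
\end{proof}

\appendix

\section{The $A_1$ singularity}\label{app:local}

\subsection{Absolute theories}
Let $\mathsf{T}=(\mathbb{C}^*)^2$ act on $\mathbb{C}^2$ with tangent weights $t_1,t_2$. Let $\cY=[\mathbb{C}^2/\pm1]$, and let $Y=T^*\mathbb{P}^1$ be the minimal resolution of $\mathbb{C}^2/\pm1$. The surface $Y$ has two fixed points $p_1,p_2$, and the tangent weights at $p_1$ are $2t_1$ and $t_2-t_1$.

Let $\mathsf{a}\in H^2_{\mathsf{T}}(Y)$ be the class of the exceptional curve, so that $\mathsf{a}|_{p_1}=2t_1$. Let $\mathbf{1}_0,\mathbf{1}_1$ be the units of the two sectors of $\cY$, and let $\mathbf{1}^0,\mathbf{1}^1$ be the dual basis. Indices are taken modulo $2$. We identify the two state spaces by the isometry
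\[
1=\mathbf{1}_0,\qquad\mathsf{a}=2\ii\,\mathbf{1}_1.
\]
In the theory of $Y$, a map of degree $j$ has weight $y^j$. In the theory of $\cY$, we allow any number $m$ of extra insertions $\mathbf{1}_1$, with weight $x^m/m!$. We denote the resulting cohomological field theories by $\Omega^Y$ and $\Omega^{\cY}$, and we put $\Lambda=e(\mathbb{E}^\vee\otimes\mathbb{C}^2)$. We set $y^{1/2}=-\ii e^{\ii x/2}$ and
\[
\xi=y^{1/2}+y^{-1/2}=2\sin(x/2).
\]

We need two known results. The first is the theorem of Pandharipande--Tseng \cite[Theorem 4 and Section 1.4]{PT}: the $R$-matrix, and hence the cohomological field theory, of $\mathrm{Hilb}^2(\mathbb{C}^2)=\mathbb{C}^2\times Y$ continues analytically from $y=0$ to $y=-1$, where it agrees with that of $[\Sym^2\mathbb{C}^2]=\mathbb{C}^2\times\cY$. In our notation,
\begin{equation}\label{eq:PT}
\Lambda\cdot\Omega^Y_{g,n}=\Lambda\cdot\Omega^{\cY}_{g,n}\qquad\text{for }2g-2+n>0.
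\end{equation}
The second is the mirror theorem for $Y$ \cite{Gi} and for $\cY$ \cite{CCIT}, which gives the $J$-functions:
\begin{align}
J^Y(z)|_{p_1}&=(1+y)^{2t_1/z}\sum_{j\geq0}\xi^{-2j}\,\frac{\prod_{l=0}^{2j-1}(2t_1-lz)}{j!\,z^j\prod_{l=1}^j(t_2-t_1+lz)},\label{eq:JY}\\
J^{\cY}(z)&=\sum_{m\geq0}\frac{\xi^m}{m!\,z^m}\prod_{\substack{0\leq b<m/2\\ b\in m/2+\mathbb{Z}}}(t_1-bz)(t_2-bz)\ \mathbf{1}_m.\label{eq:JO}
\end{align}
They are normalized by $J^Y=1+O(z^{-2})$ and $J^{\cY}=\mathbf{1}_0+x\mathbf{1}_1/z+O(z^{-2})$.

In either theory, let $\mathbb{S}(z)$ be the operator for which $(\mathbb{S}(z)\epsilon,\gamma)$ is the sum of $(\epsilon,\gamma)$ and the genus $0$ series with insertions $\epsilon/(z-\psi)$ and $\gamma$. The string and divisor equations give
\begin{equation}\label{eq:S}
\begin{gathered}
(\mathbb{S}(z)\epsilon,1)=(J,\epsilon),\\
(\mathbb{S}^Y(z)\epsilon,\mathsf{a})=(J^Y,\mathsf{a}\epsilon)-2zy\partial_y(J^Y,\epsilon),\qquad(\mathbb{S}^{\cY}(z)\epsilon,\mathbf{1}_1)=z\partial_x(J^{\cY},\epsilon).
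\end{gathered}
\end{equation}

\subsection{Edge vectors}
Fix $d\geq1$, and put $z=2t_1/d$ and $d'=\lfloor d/2\rfloor$. Define
\[
\epsilon^Y_d=\frac{[p_1]}{d\cdot d!\,z^d\,(t_2-t_1)},\qquad\epsilon^{\cY}_d=\frac{\mathbf{1}^d}{d\cdot d'!\,z^{d'}\prod_{l=0}^{d'}(t_2-t_1+lz)}.
\]

\begin{lem}\label{lem:edge}
At $z=2t_1/d$ we have $y^{-d/2}\,\mathbb{S}^Y(z)\epsilon^Y_d=\mathbb{S}^{\cY}(z)\epsilon^{\cY}_d$.
\end{lem}

\begin{proof}
At this value of $z$, the numerator in (\ref{eq:JY}) is $z^{2j}d!/(d-2j)!$ for $j\leq d'$ and is zero otherwise. Also, $y^{-d/2}(1+y)^d=\xi^d$.

In (\ref{eq:JO}), only the terms with $m\equiv d\bmod2$ pair with $\mathbf{1}^d$. Those with $m>d$ vanish because of the factor with $b=d/2$. For $m=d-2j$, the substitution $b=d/2-l$ turns the product into $\prod_{l=j+1}^{d'}lz\,(t_2-t_1+lz)$. We conclude that
\[
y^{-d/2}(J^Y,\epsilon^Y_d)=\frac1d\sum_{j=0}^{d'}\frac{\xi^{d-2j}}{(d-2j)!\,j!\,z^{d-j}\prod_{l=0}^j(t_2-t_1+lz)}=(J^{\cY},\epsilon^{\cY}_d).
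\]
Call this function $f$. By (\ref{eq:S}), both vectors in the lemma pair with $1$ to give $f$. Since $\mathsf{a}|_{p_1}=dz$, their pairings with $\mathsf{a}=2\ii\mathbf{1}_1$ are $-2zy\partial_yf$ and $2\ii z\partial_xf$. These are equal.
\end{proof}

\subsection{Relative theories}
Let $\overline Y=\mathbb{F}_2$ and $\overline{\cY}=\mathbb{P}(1,1,2)$ be the compactifications by the divisor $D_\infty=\mathbb{P}^1$. They are isomorphic near $D_\infty$.

\begin{prop}\label{prop:local}
Let $\mu=(\mu_1,\dots,\mu_\ell)$ with $\ell\geq1$. After analytic continuation, we have
\[
\sum_by^{-\mathsf{a}\cdot b/2}\,\ev_*\big(\Lambda\cap[\Mb_g(\overline Y,D_\infty;b,\mu)]^{\vir}\big)=\sum_{m\geq0}\frac{x^m}{m!}\,\ev_*\big(\Lambda\cap[\Mb_{g,m}(\overline{\cY},D_\infty;\mu)]^{\vir}\big)
\]
in $H^*_{\mathsf{T}}(D_\infty^\ell)$. Here $b$ runs over the classes with $D_\infty\cdot b=|\mu|$, and the $m$ interior markings are twisted.
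\end{prop}

\begin{proof}
We apply relative virtual localization \cite{GV}. Let $L_1,L_2$ be the closures of the images of the punctured coordinate axes. A fixed map consists of the following parts:
\begin{itemize}
\item \emph{vertices}, which are connected maps to $Y$ or $\cY$, possibly unstable;
\item \emph{edges}, which are covers of $L_1$ or $L_2$, totally ramified at both ends;
\item a possibly empty map to the rubber over $D_\infty$.
\end{itemize}
The same graphs occur on both sides. The rubber integrals, the smoothing of the target and the gluing factors at $D_\infty$ are also the same. The class $\Lambda$ restricts to the product of the classes $\Lambda$ of the parts, with a factor $t_1t_2$ for each loop of the graph. The weight $y^{-\mathsf{a}\cdot b/2}$ is the product of $y^j$ for each vertex of degree $j$ and $y^{-d/2}$ for each edge of degree $d$, because $\mathsf{a}\cdot D_\infty=0$. It remains to compare a vertex together with its adjacent edges.

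Consider an edge of degree $d$ over $L_1$. The case of $L_2$ is obtained by exchanging $t_1$ and $t_2$. The edge has $d$ automorphisms, and the tangent weight of its coarse curve at the inner end is $z=2t_1/d$. The pull-back of the tangent bundle with logarithmic poles along $D_\infty$ has no $H^1$. We list the weights of its $H^0$.

On $\overline Y$, the direction along $L_1$ gives the weights $0,z,\dots,dz$. The normal bundle of $L_1$ has degree $0$ and gives the weight $t_2-t_1$.

On $\overline{\cY}$, let $x_1,x_2$ be the coordinates of $\mathbb{C}^2$, and write the edge as $x_1=w^{d/2}$. At its outer end, $x_1\partial_{x_1}$ and $x_1\partial_{x_2}$ form a logarithmic frame. The sections are therefore $w^{d/2-l}\partial_{x_1}$ and $w^{d/2-l}\partial_{x_2}$ for $0\leq l\leq d'$. Their weights are $lz$ and $t_2-t_1+lz$.

In both cases the zero weight cancels against the scaling of the source. Gluing at the inner end inserts the class $[p_1]$ in the first case. In the second it inserts $\mathbf{1}^d$, by the splitting axiom of \cite{AGV}, with $\psi$ taken on the coarse curve. So the edge contributes the insertion $y^{-d/2}\epsilon_d^Y/(z-\psi)$, or $\epsilon_d^{\cY}/(z-\psi)$, to its vertex.

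Let a vertex have genus $g'$ and $n\geq1$ adjacent edges, with tangent weights $z_1,\dots,z_n$. Let $v_1,\dots,v_n$ be the corresponding vectors of Lemma \ref{lem:edge}, which are the same in both theories. Sum over the degree of the vertex, or over its number of twisted markings. If $2g'-2+n>0$, the comparison of descendants with ancestors \cite{KM} gives the contribution
\[
\int_{\Mb_{g',n}}\frac{\Lambda\cdot\Omega_{g',n}(v_1,\dots,v_n)}{(z_1-\psi_1)\cdots(z_n-\psi_n)}.
\]
For $(g',n)=(0,1)$ and $(0,2)$, the string and WDVV equations give the contributions
\[
z_1\,(v_1,1)\qquad\text{and}\qquad\frac{(v_1,v_2)}{z_1+z_2},
\]
with the unstable vertices included. In each degree, these formulas are identities of rational functions of the $z_j$. Their poles lie where some $z_j$ is a rational multiple of $t_2-t_1$, or where $z_1+z_2=0$, so they can be evaluated at our weights. By (\ref{eq:PT}), all three contributions agree in the two theories. There are finitely many graphs, and the proposition follows.
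\end{proof}

\section{Initial conditions}\label{app:initial}

Here $X=S^{[2]}$ for a general elliptic $K3$ surface $S$. We use the fact that a virtual class depends only on the moduli stack and the $K$-theory class of its obstruction theory \cite{Si}. The invariants of $T^*\mathbb{P}^2$ that appear in the first lemma were computed in \cite{COT}.

\begin{lem}\label{lem:plane}
We have $\cA[-\frac52]=\frac18$, $\cB[-\frac52]=\frac1{192}$ and $\cI[-\frac52]=\frac1{128}$.
\end{lem}

\begin{proof}
We use the class $B-A$. An irreducible curve of $X$ lying over the class $B$ is of one of two kinds. Either it is a line in the Lagrangian plane $B^{[2]}\cong\mathbb{P}^2$, and has class $B-A$, or it is obtained by adding a fixed point outside $B$, and has class $B$. So every stable map of class $B-A$ has a line in this plane as its image. The normal bundle $\Omega_{\mathbb{P}^2}$ has no sections on a line. Hence the moduli stacks and their reduced classes are those of $T^*\mathbb{P}^2$ in degree $1$.

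We localize with respect to the maximal torus of $PGL_3$, which preserves the symplectic form. Let $\{i,j,l\}$ index the fixed points, and let $w_{ij}$ be the tangent weight at $i$ of the line through $i$ and $j$. The tangent weights of $T^*\mathbb{P}^2$ at $i$ are $\pm w_{ij}$ and $\pm w_{il}$. By Mumford's relation, a contracted component of genus $g'$ attached to this line at $i$ multiplies the genus $0$ contribution by
\[
(w_{ij}w_{il})^{2g'}\int_{\Mb_{g',1}}\frac1{w_{ij}(w_{ij}-\psi)}=\frac1{g'!}\Big(\frac{w_{il}^2}{24\,w_{ij}}\Big)^{g'}.
\]
By the string equation, the factor is the same in the presence of a marking. Now
\[
\frac{w_{il}^2}{w_{ij}}+\frac{w_{jl}^2}{w_{ji}}=w_{il}+w_{jl}
\]
is the restriction of the first Chern class $c_1$ of the dual plane. Thus the genus $g$ invariants are obtained from those of genus $0$ by inserting $\frac1{g!}(c_1/24)^g$ on the dual plane. This gives
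\[
\cI[-\tfrac52]=\tfrac12\big(\tfrac3{24}\big)^2,\qquad\ev_*[\Mb_{1,1}(X,B-A)]^{\red}=\tfrac3{24}[\mathbb{P}^2].
\]
Since $\int_{\mathbb{P}^2}DD'=(h,D)(h,D')$, equation (\ref{eq:fujiki}) shows that $[\mathbb{P}^2]=\frac12h^2+\frac1{24}c_2$. The values of $\cA$ and $\cB$ follow.
\end{proof}

\begin{lem}\label{lem:fiber}
We have $\cA[-\frac12]=\cB[-\frac12]=\cI[-\frac12]=0$.
\end{lem}

\begin{proof}
We use the class $A$. Since $E\cdot A<0$, the stack $\Mb_{g,n}(X,A)$ is the stack of degree $1$ stable maps to the fibers of $p:E\to S$. The bundle $T_X|_E$ has a filtration with quotients $T_{E/S}$, $p^*T_S$ and $\mathcal{O}_E(E)$. Let $\pi$ be the universal curve and $f$ the universal map. The reduced class is the virtual class along the fibers over $S$, multiplied by
\[
c_g\big(R^1\pi_*f^*\mathcal{O}_E(E)\big)\,e(\mathbb{E}^\vee\otimes T_S)=c_g\big(R^1\pi_*f^*\mathcal{O}_E(E)\big)\,c_2(S)^g.
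\]
This vanishes for $g=2$. For $g=n=1$, the reduced class is a cycle of dimension $2$ supported over finitely many points of $S$. Its image under evaluation lies in a union of curves, so its push-forward is zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} D. Abramovich and B. Fantechi, \emph{Orbifold techniques in degeneration formulas}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 16 (2016).

\bibitem{AGV} D. Abramovich, T. Graber and A. Vistoli, \emph{Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. 130 (2008).

\bibitem{Be} K. Behrend, \emph{The product formula for Gromov--Witten invariants}, J. Algebraic Geom. 8 (1999).

\bibitem{BCR} A. Brini, R. Cavalieri and D. Ross, \emph{Crepant resolutions and open strings}, J. Reine Angew. Math. 755 (2019).

\bibitem{BG} J. Bryan and T. Graber, \emph{The crepant resolution conjecture}, Algebraic Geometry, Seattle 2005, Proc. Sympos. Pure Math. 80 (2009).

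\bibitem{BOPY} J. Bryan, G. Oberdieck, R. Pandharipande and Q. Yin, \emph{Curve counting on abelian surfaces and threefolds}, Algebr. Geom. 5 (2018).

\bibitem{CL} S. Canning and H. Larson, \emph{On the Chow and cohomology rings of moduli spaces of stable curves}, arXiv:2208.02357.

\bibitem{COT} Y. Cao, G. Oberdieck and Y. Toda, \emph{Gopakumar--Vafa type invariants of holomorphic symplectic 4-folds}, Comm. Math. Phys. 405 (2024), arXiv:2201.10878.

\bibitem{CCIT} T. Coates, A. Corti, H. Iritani and H.-H. Tseng, \emph{Computing genus-zero twisted Gromov--Witten invariants}, Duke Math. J. 147 (2009).

\bibitem{Co} K. Costello, \emph{Higher genus Gromov--Witten invariants as genus zero invariants of symmetric products}, Ann. of Math. 164 (2006).

\bibitem{EZ} M. Eichler and D. Zagier, \emph{The theory of Jacobi forms}, Progr. Math. 55, Birkh\"auser, 1985.

\bibitem{Gi} A. Givental, \emph{Elliptic Gromov--Witten invariants and the generalized mirror conjecture}, Integrable Systems and Algebraic Geometry, World Scientific, 1998.

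\bibitem{GV} T. Graber and R. Vakil, \emph{Relative virtual localization and vanishing of tautological classes on moduli spaces of curves}, Duke Math. J. 130 (2005).

\bibitem{HW} L. Herr and J. Wise, \emph{Costello's pushforward formula: errata and generalization}, Manuscripta Math. 171 (2023).

\bibitem{KM} M. Kontsevich and Yu. Manin, \emph{Relations between the correlators of the topological sigma-model coupled to gravity}, Comm. Math. Phys. 196 (1998).

\bibitem{KT} M. Kool and R. Thomas, \emph{Reduced classes and curve counting on surfaces I: theory}, Algebr. Geom. 1 (2014).

\bibitem{LR} A.-M. Li and Y. Ruan, \emph{Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3-folds}, Invent. Math. 145 (2001).

\bibitem{Li} J. Li, \emph{A degeneration formula of GW-invariants}, J. Differential Geom. 60 (2002).

\bibitem{MP} D. Maulik and R. Pandharipande, \emph{Gromov--Witten theory and Noether--Lefschetz theory}, A Celebration of Algebraic Geometry, Clay Math. Proc. 18 (2013).

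\bibitem{MPT} D. Maulik, R. Pandharipande and R. Thomas, \emph{Curves on $K3$ surfaces and modular forms}, J. Topol. 3 (2010).

\bibitem{Ne} D. Nesterov, \emph{On the Hilbert--Chow crepant resolution conjecture}, arXiv:2601.03036.

\bibitem{NO} D. Nesterov and G. Oberdieck, \emph{Elliptic curves in hyper-K\"ahler varieties}, Int. Math. Res. Not. (2021).

\bibitem{O1} G. Oberdieck, \emph{Gromov--Witten invariants of the Hilbert schemes of points of a $K3$ surface}, Geom. Topol. 22 (2018).

\bibitem{O2} G. Oberdieck, \emph{Gromov--Witten theory and Noether--Lefschetz theory for holomorphic-symplectic varieties}, Forum Math. Sigma 10 (2022).

\bibitem{O3} G. Oberdieck, \emph{Holomorphic anomaly equations for the Hilbert scheme of points of a $K3$ surface}, Geom. Topol. 28 (2024), arXiv:2202.03361.

\bibitem{OP} G. Oberdieck and A. Pixton, \emph{Holomorphic anomaly equations and the Igusa cusp form conjecture}, Invent. Math. 213 (2018).

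\bibitem{OSY} G. Oberdieck, J. Shen and Q. Yin, \emph{Rational curves in holomorphic symplectic varieties and Gromov--Witten invariants}, Adv. Math. 357 (2019).

\bibitem{PT} R. Pandharipande and H.-H. Tseng, \emph{Higher genus Gromov--Witten theory of $\mathsf{Hilb}^n(\mathbb{C}^2)$ and CohFTs associated to local curves}, Forum Math. Pi 7 (2019), arXiv:1707.01406.

\bibitem{Si} B. Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, Frobenius Manifolds, Aspects Math. E36, Vieweg, 2004.

\bibitem{Wi} J. Wise, \emph{The genus zero Gromov--Witten invariants of $[\mathrm{Sym}^2\mathbb{P}^2]$}, arXiv:math/0702219.

\end{thebibliography}

\end{document}
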